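\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\hypersetup{colorlinks=true,linkcolor=black}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\GmL}{\mathbb G_{\mathrm m,L}}
\newcommand{\oo}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\bir}{Bir}
\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\sym}{Sym}

\begin{document}
\title{Finite abelian groups of corank at most two and characterizations of rational and ruled varieties}
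\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a rationally connected variety of dimension $n$ over an algebraically closed field of characteristic zero. We prove that $X$ is rational if and only if $\bir(X)$ contains $(\Z/m\Z)^{n-1}$ for arbitrarily large $m$. For $n\geq3$, we prove that $X$ is ruled if $\bir(X)$ contains $(\Z/m\Z)^{n-2}$ for arbitrarily large $m$. The main tool is a uniform positivity theorem for discriminants of rationally connected fibrations. We also treat non-closed fields and give applications to the Jordan property.
\end{abstract}

\tableofcontents

\section{Introduction}
An algebraic torus acting on a variety $X$ supplies $\bir(X)$ with finite abelian subgroups of unbounded order. It is natural to ask how much of the torus can be recovered from these subgroups. For rationally connected $X$ of dimension $n$, Prokhorov and Shramov \cite{ps1} showed, using the boundedness of Fano varieties later proved by Birkar \cite{bab}, that every finite subgroup of $\bir(X)$ has an abelian subgroup of bounded index with at most $n$ generators. J.~Xu determined what happens at the maximal rank.

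\begin{thm}[{\cite[Theorem 4.5]{xu}}]\label{xu}
Let $X$ be a rationally connected $n$-fold over a field of characteristic zero with all roots of unity. If $(\Z/p\Z)^n\subset\bir(X)$ for a prime $p$ that is large in terms of $n$, then $X$ is rational.
\end{thm}

Write $r(X)$ for the largest $r$ such that $\bir(X)$ contains $(\Z/m\Z)^r$ for arbitrarily large $m$. This invariant was studied by Golota \cite{go}. A variety is \emph{ruled} if it is birational to $\BP^1\times Y$ over the ground field; equivalently, $\Gm$ acts faithfully on some model. For rationally connected varieties, the problem posed in \cite[Question 1.2]{xu} can be put as follows.

\begin{quest}\label{quest}
Is a rationally connected variety with $r(X)>0$ ruled? Is it birational to $\BP^{r(X)}\times Y$?
\end{quest}

Theorem \ref{xu} treats $r(X)=n$. The maximal rank was investigated further by Moraga \cite{mo1} and Golota \cite{go}. In smaller rank, the equivariant minimal model program only yields a torus action on the base of some fibration; see \cite{mo2}. The difficulty, pointed out in \cite[Remark 4.6]{xu}, is to pass from the base to $X$. We overcome it for the next two values of the rank, in every dimension.

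Throughout, $k$ is a field of characteristic zero containing all roots of unity.

\begin{thm}[see Theorem \ref{one}]\label{A}
Let $X$ be a rationally connected variety of dimension $n\geq2$ over $k$. Then $r(X)\geq n-1$ if and only if $X$ is birational to $\BP^{n-1}\times C$ for a conic $C$. For algebraically closed $k$, this holds if and only if $X$ is rational.
\end{thm}

\begin{thm}[see Theorem \ref{two}]\label{B}
Let $X$ be a rationally connected variety of dimension $n\geq3$ over $k$. If $r(X)\geq n-2$, then $X$ is ruled.
\end{thm}

The case $n=3$ contains the problem on threefolds raised in \cite[Question 4.8]{ps4}, since a ruled rationally connected threefold over an algebraically closed field is rational. In contrast with Theorem \ref{xu}, the size of $m$ needed in Theorem \ref{A} must depend on $X$ (Example \ref{example}).

The two theorems sharpen the Jordan property as follows.

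\begin{cor}\label{jordan}
Let $X$ be a rationally connected $n$-fold over an algebraically closed field $k$. If $X$ is not rational, then every finite subgroup of $\bir(X)$ has an abelian subgroup with at most $n-2$ generators whose index is bounded in terms of $X$. If $n\geq3$ and $X$ is not ruled, then $n-3$ generators suffice.
\end{cor}

For an arbitrary variety $X$, let $d$ be the dimension of the fibres of its maximal rationally connected (MRC) fibration. Let $\nu$ be the dimension of the automorphism group of a quasi-minimal model of the base. For large primes $p$, the $p$-subgroups of $\bir(X)$ have rank at most $d+2\nu$ \cite[Proposition 2.12]{xu}.

\begin{cor}\label{mixed}
Let $k$ be algebraically closed, and suppose that $\bir(X)$ contains $(\Z/p\Z)^r$ for infinitely many primes $p$. If $d\geq2$ and $r\geq d+2\nu-1$, then $X$ is birational to $\BP^{d-1}\times Y$. If $d\geq3$ and $r\geq d+2\nu-2$, then $X$ is ruled.
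\end{cor}

Rank $n-3$ does not force rationality, as the product of $\BP^{n-3}$ with the Artin--Mumford threefold \cite{am} shows. We do not decide whether rank $n-2$ forces rationality over an algebraically closed field when $n\geq4$. Nor do we settle Question \ref{quest} for $r(X)\leq n-3$.

\medskip
\noindent\emph{Sketch of ideas.}
A large group $G$ of rank $r$ gives an equivariant fibration $f\colon X\dashrightarrow T$ with $\dim T=r$. In our two cases the fibres are conics or rational surfaces. The places where the generic fibre has birationally bad reduction form a $G$-invariant divisor $\Delta$ on each model of $T$. Fix a small $\varepsilon>0$, depending only on $n$.

If $K_T+\varepsilon\Delta$ is not pseudo-effective, boundedness of Fano varieties gives a $\Gm$-action on $T$ that preserves $\Delta$. Its generic element lifts to $X$, and letting this element degenerate shows that $X$ is ruled.

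If $K_T+\varepsilon\Delta$ is pseudo-effective, we show that $f$ does not depend on $G$. Then $G$ acts on a fixed pair with pseudo-effective log canonical class, and this bounds its order. The uniqueness of $f$ comes from an inequality
$$K_X+A\geq f^*(K_T+2\varepsilon\Delta),$$
valid for every polarization $A$ with $K_X+A$ pseudo-effective. Its prototype is Sarkisov's inequality for conic bundles \cite{sa}. Theorem \ref{A} requires it for fibres of any dimension, with no bound on their degree. We prove it by descending a tower of Mori fibre spaces, a device used for boundedness problems in \cite{bds,fib}.

\medskip
Varieties are geometrically integral. Rational connectedness, singularities and positivity are tested over the algebraic closure. A \emph{fibration} is a dominant rational map whose generic fibre is a rationally connected variety. We identify two fibrations of $X$ if they define the same subfield of $k(X)$. Compositions of fibrations are fibrations \cite{ghs}. A \emph{conic} is a smooth projective curve of genus zero. Boundaries are $\Q$-divisors, and all constants are rational. We use the minimal model program (MMP) of \cite{bchm}, also equivariantly and over non-closed fields.

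\medskip
\noindent\textbf{List of constants:}
$$\begin{array}{rlcrl}
J(n,\varepsilon):&\text{Lemma \ref{dich}}&\qquad&\varepsilon_1(n):&\text{Theorem \ref{ineq}}\\
J(n):&\text{Lemma \ref{torus}}&&\varepsilon_2(n,N):&\text{Proposition \ref{unique2}}
\end{array}$$

\section{Birational automorphisms of marked varieties}

\begin{defn}
A \emph{marking} of a projective variety $T$ is a set $\cS$ of divisorial valuations of $k(T)$ whose centres all lie in one proper closed subset. On a normal model $T'$, we write $\cS_{T'}$ for the sum of the marked prime divisors. A smooth projective model is \emph{adapted} if all the centres lie in a simple normal crossing divisor. The stabilizer of $\cS$ in $\bir(T)$ is denoted by $\bir(T,\cS)$.
\end{defn}

Let $0<\varepsilon\leq1/3$. If $T$ is adapted, the pair $(T,\varepsilon\cS_T)$ is terminal. So for a birational morphism $\pi\colon T'\to T$ from a smooth projective model,
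\begin{equation}\label{terminal}
K_{T'}+\varepsilon\cS_{T'}=\pi^*(K_T+\varepsilon\cS_T)+E,
\end{equation}
where $E\geq0$ is exceptional and contains every exceptional divisor. We call $\cS$ \emph{$\varepsilon$-large} if $K_T+\varepsilon\cS_T$ is pseudo-effective on an adapted model. It is then pseudo-effective on every smooth projective model.

The first lemma adapts to pairs the argument with quasi-minimal models in \cite{ps2}.

\begin{lem}\label{bounded}
If $T$ is rationally connected and $\cS$ is $\varepsilon$-large, then $\bir(T,\cS)$ has bounded finite subgroups.
\end{lem}
\begin{proof}
We may assume that $k$ is algebraically closed and $T$ is adapted. Consider the prime divisors of $T$ outside the negative part $N_\sigma(K_T+\varepsilon\cS_T)$ of the divisorial Zariski decomposition. By \eqref{terminal}, this set of valuations is independent of the adapted model. Hence it is preserved by $\bir(T,\cS)$.

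Let $H$ be a sufficiently small ample $\Q$-divisor. A log terminal model $Y$ of $K_T+\varepsilon\cS_T+H$ contracts exactly the components of this negative part. Thus $\bir(T,\cS)$ acts on $Y$ by isomorphisms in codimension one. The group $\mathrm{Cl}(Y)$ is finitely generated. By Minkowski's theorem, every finite subgroup of $\bir(T,\cS)$ has a subgroup of bounded index that fixes a given very ample class. This subgroup lies in the linear algebraic group $\Gamma$ of automorphisms of $Y$ preserving that class and $\cS_Y$.

It suffices to show that $\Gamma$ contains no $\Gm$, for then its neutral component is torsion-free. Otherwise, take a $\Gm$-equivariant resolution $Y'\to Y$ on which the rational quotient map is a morphism. The divisor $\cS_{Y'}$ is invariant, so it has degree at most $2$ on a general fibre $C\simeq\BP^1$. Then $(K_{Y'}+\varepsilon\cS_{Y'})\cdot C\leq-2+2\varepsilon<0$, a contradiction.
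\end{proof}

The next two lemmas follow the method of \cite{xu}; compare also \cite{mo1,mo2}.

\begin{lem}\label{dich}
There is a constant $J(n,\varepsilon)$ with the following property. Let $T$ be rationally connected with $1\leq\dim T\leq n$. Let $\cS$ be a marking that is not $\varepsilon$-large, and let $G\subset\bir(T,\cS)$ be finite abelian. Then one of the following holds.

(a) We have $k(T)=L(t)$, where $L$ is a $G$-stable subfield and $t$ is a $G$-eigenfunction transcendental over $L$. No closed point of $\GmL=\operatorname{Spec}L[t^{\pm1}]$ is marked.

(b) There is a $G$-equivariant fibration $T\dashrightarrow Z$ with $\dim Z<\dim T$ such that the kernel of $G\to\bir(Z)$ has order at most $J(n,\varepsilon)$. Its generic fibre has a normal projective model $F$ with $-(K_F+\varepsilon\cS_F)$ ample.
\end{lem}
\begin{proof}
Run a $G$-equivariant $(K_T+\varepsilon\cS_T)$-MMP from an equivariant adapted model. It ends with a $G$-Mori fibre space over some $Z$. The generic fibre $F$ is a $2/3$-lc Fano variety over $K=k(Z)$, and $-(K_F+\varepsilon\cS_F)$ is ample. By \cite{bab}, a bounded multiple $-jK_F$ embeds $F$ and $\cS_F$ with bounded degrees in a projective space of bounded dimension.

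The group $G$ acts $k$-linearly on $H^0(F,-jK_F)$, so this space has a $K$-basis of $G$-eigenvectors. Let $D$ be the stabilizer of $F$ and $\cS_F$ in the corresponding diagonal torus of $\mathrm{PGL}$. It is the stabilizer of their ideals in a bounded degree. Hence it is cut out by characters from a fixed finite list, namely differences of weights of Pl\"ucker coordinates. The kernel of $G\to\bir(Z)$ embeds in $D(K)$. If $D$ is finite, we obtain (b).

Otherwise $D$ contains a copy of $\Gm$, whose action commutes with $G$. The field $k(T)$ is generated by common eigenfunctions of $G$ and $\Gm$. Some monomial $t$ in them has weight one for $\Gm$. Then $k(T)=L(t)$ with $L=k(T)^{\Gm}$. An invariant open subset of $F$ has the form $\Gm\times F_1$ with $K(F_1)=L$. So each closed point of $\GmL$ defines a non-invariant prime divisor of $F$, and such a divisor is not marked.
\end{proof}

In case (a), the kernel of the action of $G$ on $L$ is cyclic. We shall use two elementary facts. A quotient of $(\Z/m\Z)^r$ by a cyclic subgroup contains $(\Z/m\Z)^{r-1}$. A quotient by a subgroup of order at most $J$ contains $(\Z/m'\Z)^r$ for some $m'\geq m/J$.

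\begin{lem}\label{torus}
There is a constant $J(n)$ with the following property. Let $X$ be rationally connected of dimension at most $n$, and let $(\Z/m\Z)^r\subset\bir(X)$ with $m>J(n)$. Then there is a fibration $X\dashrightarrow\Gm^r$, equivariant for a subgroup whose image in $\bir(\Gm^r)$ is $(\Z/m'\Z)^r$ with $m'\geq m/J(n)$. In particular, $r\leq\dim X$.
\end{lem}
\begin{proof}
We claim that every finite abelian $G\subset\bir(X)$ admits an equivariant fibration $X\dashrightarrow\Gm^R$, with $G$ acting on the base by translations and with kernel of order at most $J(n,1/3)^{\dim X}$. Apply Lemma \ref{dich} to the empty marking and use induction on the dimension. In case (a), multiply the fibration for $L$ by the coordinate $t$. In case (b), compose with the fibration for $Z$. This proves the claim.

Put $J(n)=J(n,1/3)^n$. The image of $(\Z/m\Z)^r$ contains $(\Z/m'\Z)^r$ with $m'\geq m/J(n)>1$. This subgroup is a direct summand of $\mu_{m'}^R$. After a monomial change of coordinates, it is $\mu_{m'}^r\times\{1\}$. Now project to the first $r$ coordinates.
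\end{proof}

\section{Discriminants of rationally connected fibrations}

Let $f\colon X\dashrightarrow T$ be a fibration and $v$ a divisorial valuation of $k(T)$. A divisorial extension $w$ of $v$ to $k(X)$ is \emph{split} if it has ramification index one and $k(v)$ is algebraically closed in $k(w)$. Let $\cN(f)$ be the set of $v$ with no split extension. This is a marking, because $f$ has a smooth model with geometrically integral fibres over an open subset of $T$.

Suppose the generic fibre is birational to $\BP^j\times C$ for a conic $C$. Then $\cN(f)$ is the set of valuations at which the Brauer class of $C$ ramifies. Indeed, this class vanishes in $k(X)$, whereas a nonzero residue would survive in a split extension. At an unramified place, $C$ has a smooth model.

We use slopes of torsion-free sheaves with respect to a movable curve class $\gamma$. Harder--Narasimhan filtrations exist, and reflexive tensor products preserve semistability \cite{gkp}. A divisor is pseudo-effective if and only if it is non-negative on all such classes; for divisors defined over $k$, Galois invariant classes suffice. We also need four known results.

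\begin{itemize}
\item[(F1)] The $\delta$-lc Fano varieties $F$ of dimension at most $d$ are bounded. There is $\tau=\tau(d,\delta)>0$ such that if $(F,\Theta)$ is $\delta$-lc and $\Theta,\Gamma\sim_\Q-K_F$ are effective, then $(F,\Theta+\tau\Gamma)$ is $\delta/2$-lc \cite[Theorems 1.1 and 1.8]{bab}. We take $1/\tau$ to be an integer greater than one.

\item[(F2)] Let $h\colon W\to Z$ be a contraction of smooth projective varieties, with $K_{W/Z}+\Theta\sim_\Q h^*D$. Here $\Theta$ need not be effective, but on the generic fibre it is assumed to be the crepant pull-back of a klt pair. For a prime divisor $P\subset Z$ put
$$b_P=\sup_w\,\bigl(1-a(w)/e(w)\bigr),$$
where $w$ runs through the divisorial valuations over $P$, $a(w)$ is the log discrepancy and $e(w)$ is the ramification index. Then $D-\sum b_PP$ is pseudo-effective \cite{amb}.

\item[(F3)] For $h$ as above, let $\Theta\geq0$ be klt on the generic fibre. Let $M$ be a Cartier divisor with $M+h^*D\sim_\Q q(K_{W/Z}+\Theta)$, where $q$ is a positive integer. Then $\mu_{\min}(h_*\oo(M))\geq-D\cdot\gamma$. For $D=0$ this follows from weak positivity \cite{ca,pt}. The general case follows by passing to a general finite flat cover of $Z$ on which the class of $D$ is integral.

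\item[(F4)] Let $Y\to Z$ be a contraction of relative dimension at most $d$ with $-K_Y$ big over $Z$. If $(Y,\Theta)$ is $\delta$-lc and $K_Y+\Theta\sim_{\Q,Z}0$, then the generalized pair induced on $Z$ is $\delta'$-lc, where $\delta'>0$ depends only on $d$ and $\delta$ \cite[Theorem 1.1]{fib}.
\end{itemize}

We begin with a single Mori fibre space $Y\to Z$ of projective $\Q$-factorial varieties. Since the relative Picard number is one, each prime divisor $P\subset Z$ is dominated by a unique prime divisor $w_P\subset Y$. The use of Hilbert points below is in the spirit of Cornalba and Harris \cite{ch}.

\begin{prop}\label{fano}
Given $d$ and $0<\delta\leq1/2$, there is $\varepsilon>0$ with the following property. Let $g\colon Y\to Z$ be a Mori fibre space whose generic fibre $F$ has dimension at most $d$. Let $(Y,\Theta)$ be $\delta$-lc with $K_Y+\Theta\sim_\Q g^*(K_Z+D)$. Let $\Sigma$ be a reduced divisor such that $\Theta-\delta\Sigma$ is $\Q$-linearly equivalent to an effective divisor.

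Then there is a reduced divisor $\Delta$ on $Z$ such that $D-\varepsilon\Delta$ is pseudo-effective and every prime divisor $P\not\subset\Delta$ satisfies:

(1) $w_P$ is split over $P$ and is not a component of $\Sigma$;

(2) if $F$ and $\Sigma_F$ are smooth, they extend to a smooth Fano scheme over $\oo_{Z,P}$ and a smooth relative divisor in it, and the special fibre defines the valuation $w_P$.
\end{prop}
\begin{proof}
Write $\Theta\sim_\Q\delta\Sigma+\Gamma$ with $\Gamma\geq0$. Replace $\Theta$ by $(1-\tau)\Theta+\tau(\delta\Sigma+\Gamma)$ and decrease $\delta$. By (F1), we may assume that $\Theta\geq\delta\Sigma$ and that $(F,\Theta_F)$ is $\delta$-lc. We shall not use the singularities of the pair outside the generic fibre. From now on, $\tau$ refers to the new $\delta$, and ``bounded'' means bounded in terms of $d$ and $\delta$.

Choose a resolution $Z'\to Z$ and a log resolution $\pi\colon W\to Y$ with a morphism $h\colon W\to Z'$. Let $\Theta_W$ be the crepant pull-back of $\Theta$. For each exceptional prime divisor $P\subset Z'$, choose a prime divisor $w_P\subset W$ dominating it. Add a multiple of $h^*P$ to $\Theta_W$ so that $w_P$ has non-negative coefficient. Then
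$$K_{W/Z'}+\Theta_W\sim_\Q h^*D',$$
where $D'$ pushes forward to $D$, and all $b_P$ are non-negative. By (F2), $D'$ is pseudo-effective. Fix a movable class $\gamma$ on $Z'$ and put $x=D'\cdot\gamma\geq0$.

Choose a bounded integer $m\geq1/\delta$ with $-mK_F$ very ample. Let $\ell$ be a bounded integer, large enough for Steps 3 and 4. Let $V$ be a large multiple of the sum of the $\pi$-exceptional prime divisors other than the $w_P$. For $j=m$ and $j=\ell m$, put
$$\cE_j=\bigl(h_*\oo_W(jV-jK_{W/Z'})\bigr)^{**},\qquad q=j/\tau.$$
The generic stalk of $\cE_j$ is $H^0(F,-jK_F)$. At a non-exceptional $P$, its stalk consists of the sections with no pole along $w_P$. Let $\cI_j\subset\cE_j$ be the subsheaf of sections vanishing on $\Sigma_F$.

\emph{Step 1: $\mu_{\min}(\cI_j)$ and $\mu_{\min}(\cE_j)$ are at least $-(q+j)x$.}
Let $E$ be the horizontal part of the discrepancy divisor $K_W-\pi^*K_Y$. Let $\Sigma'$ be the strict transform of the horizontal part of $\Sigma$. Put
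$$\Theta^+=(1+\tau)\Theta_W+\tau E+(R-\Sigma')/q,$$
where $R$ is the smallest effective integral divisor making $\Theta^+$ effective. It is supported in $V$. On the generic fibre, $(1+\tau)\Theta_W+\tau E$ is the crepant pull-back of $(1+\tau)\Theta_F$. Hence $\Theta^+$ is klt there, by (F1). The divisor $M=-jK_{W/Z'}+jE+R-\Sigma'$ is integral, and
$$M+(q+j)h^*D'\sim_\Q q(K_{W/Z'}+\Theta^+).$$
For $V$ large, $h_*\oo(M)$ is a subsheaf of $\cI_j$ of full rank. So (F3) gives the bound for $\cI_j$. Omitting $\Sigma'$ gives the bound for $\cE_j$.

\emph{Step 2: $\mu_{\max}(\cE_j)\leq qx$.}
Let $\mathcal F\subset\cE_j$ be the maximal destabilizing subsheaf. Over a suitable open set $U\subset Z'$ whose complement has codimension at least two, let $\Pi$ be the bundle of lines in $\mathcal F$. Write $\xi$ for the class of $\oo_\Pi(1)$. On $W\times_{Z'}\Pi$ there is a tautological divisor $\Gamma\sim-jK_{W/Z'}+\xi$ with $\Gamma+jV\geq0$.

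Consider $(1-\tau)\Theta_W+\Gamma/q$. On the generic fibre over $\Pi$, it is the crepant pull-back of a klt pair, by (F1). Every prime divisor of $\Pi$ is dominated by a divisor with non-negative coefficient. Apply (F2) on smooth compactifications. It shows that $(1-\tau)D'+\xi/q$, and hence $\xi+qD'$, is pseudo-effective up to a divisor supported outside $\Pi$.

If $H$ is ample on $Z'$, then $\xi+cH$ is big for $c\gg0$. So for every rational $\eta>0$ there is $a>0$ such that
$$\bigl(\sym^a\mathcal F^*\bigr)^{**}\otimes\oo\bigl(a(qD'+\eta H)\bigr)$$
has a nonzero section. Semistability gives $\mu(\mathcal F)\leq qx+\eta H\cdot\gamma$. Let $\eta$ tend to zero.

\emph{Step 3: construction of $\Delta$.}
Embed $F$ by $-mK_F$. Let $\Xi=F$, or let $\Xi=\Sigma_F$ when $F$ and $\Sigma_F$ are smooth and nonempty. Accordingly, put $\mathcal Q=\cE_{\ell m}$ or $\mathcal Q=\cE_{\ell m}/\cI_{\ell m}$. The Hilbert polynomial of $\Xi$ belongs to a fixed finite set. For $\ell$ large, the map
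$$\rho\colon\sym^\ell\cE_m\to\mathcal Q$$
is generically surjective and represents the Hilbert point of $\Xi$.

Define a closed invariant subset $\mathfrak B$ of the Hilbert scheme as follows. If $\Xi=F$, it contains the subschemes that are not geometrically integral. If $\Xi$ is smooth, it contains the non-smooth subschemes. The affine cone over $\mathfrak B$ in the Pl\"ucker space is cut out by a $\mathrm{GL}$-stable space $I$ of forms of bounded degree $c\geq1$. Evaluation on $\rho$ gives, outside codimension two, a nonzero map
$$I(\cE_m)\longrightarrow(\det\mathcal Q)^{\otimes c}.$$
Here $I(\cE_m)$ is the associated sheaf, a direct summand of a bounded tensor power of $\cE_m$. The map vanishes along every $P$ at which $\rho$ is not surjective or the flat limit of $\Xi$ lies in $\mathfrak B$. The sum of these divisors therefore has $\gamma$-degree at most $c\deg\mathcal Q-\mu_{\min}(I(\cE_m))$. By Steps 1 and 2, this is at most a bounded multiple of $x$.

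Add the divisors with $b_P\geq\delta$. By (F2), their total degree is at most $x/\delta$. Let $\Delta'$ be the union of all the divisors collected. It is independent of $\gamma$. Thus $D'-\varepsilon\Delta'$ is pseudo-effective for some $\varepsilon=\varepsilon(d,\delta)>0$. Let $\Delta$ be the push-forward of $\Delta'$.

\emph{Step 4: the fibre over $P\not\subset\Delta$.}
Let $\mathcal Y$ be the closure of $F$ in $\BP(\cE_m)$ over $\oo_{Z,P}$. Its special fibre $F_0$ is geometrically integral, so it defines a split valuation $w$. Since $b_P<\delta\leq1/2$, the divisor $w_P$ has ramification index one and coefficient less than $\delta$ in $\Theta$. In particular, it is not in $\Sigma$. It remains to prove that $w_P=w$.

Let $y\in F_0$ be the centre of $w_P$. As $\rho$ is surjective at $P$, a form of degree $\ell$ that is nonzero on $F_0$ gives a primitive element of $(\cE_{\ell m})_P$. Such an element has order zero along $w_P$. Hence no form of degree at most $\ell$ vanishes at $y$ without vanishing on $F_0$. The singular locus of $F_0$ lies on a hypersurface of bounded degree not containing $F_0$. So, for $\ell$ large, $\mathcal Y$ is smooth over $\oo_{Z,P}$ at $y$.

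Suppose that $y$ is not the generic point of $F_0$. Near $y$, the crepant transform of $\Theta$ is $\overline{\Theta}_F+\theta F_0$ with $\theta\leq b_P<1/2$. The exceptional valuation $w_P$ has discrepancy at most zero for this pair. Therefore $\operatorname{mult}_y\overline{\Theta}_F\geq1/2$.

Restrict $\overline{\Theta}_F$ to $F_0$ and push it forward by a general finite linear projection to $\BP^{\dim F}$. We get an effective divisor $\Theta_0$ of bounded degree, with multiplicity at least $1/2$ at the image of $y$. The multiplier ideal of $2d\,\Theta_0$ vanishes at this point. By Nadel vanishing and Castelnuovo--Mumford regularity, it is generated by forms of bounded degree \cite[Chapters 9 and 10]{la}. Pulling back one of them gives a contradiction for $\ell$ large. The degree bounds in this step do not depend on $\ell$, so $\ell$ can be chosen bounded.
\end{proof}

To iterate the proposition, we record what passes from one base to the next.

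\begin{defn}
Let $T$ be smooth projective and $0<\delta\leq1/2$. A \emph{$\delta$-datum} $(Z,\Theta,S)$ over $T$ consists of a projective $\Q$-factorial $\delta$-lc pair $(Z,\Theta)$, a morphism $Z\to T$ that is a fibration, and a reduced divisor $S$. We require that $\Theta-\delta S$ be big and that $K_Z+\Theta$ be pseudo-effective on the generic fibre.

The datum \emph{dominates} a $\Q$-divisor $M$ on $T$ if $K_Z+\Theta-M|_Z+E$ is pseudo-effective for some divisor $E$ whose image in $T$ has codimension at least two.
\end{defn}

We may always decrease $S$ or $\delta$. If $\sigma\colon Z\to T$ is birational, then the datum dominates $K_T+\delta\sigma_*S$.

\begin{lem}\label{step}
Given $n$ and $\delta$, there is $\delta_1>0$ with the following property. Let $(Z,\Theta,S)$ be a $\delta$-datum with $\dim T<\dim Z\leq n$. Assume that $S$ is vertical over $T$, or that the generic fibre is a curve on which $\delta\deg S<2$. Then there are a birational map $Z\dashrightarrow Y$ and a Mori fibre space $Y\to Z_1$, both over $T$, and a $\delta_1$-datum $(Z_1,\Theta_1,S_1)$ such that:

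(1) every divisor dominated by the new datum is dominated by the old one;

(2) assertions (1) and (2) of Proposition \ref{fano} hold for every $P\not\subset S_1$. Here $\Sigma$ is the sum of the strict transform of $S$ and the prime divisors of $Y$ that are vertical over $T$ and exceptional over $Z$.
\end{lem}
\begin{proof}
We define a model $W\to Z$ and boundaries $\Psi_c$ on it for $0\leq c\leq1$.

Suppose first that $K_Z+\Theta/2$ is pseudo-effective on the generic fibre. Take a log resolution $\pi\colon W\to Z$ of $\Theta+S$, with $W=Z$ if the pair is already log smooth. Let $E$ be the reduced exceptional divisor and $E^v$ its vertical part. Put
$$\Psi_c=\tfrac{\delta}{2}(\pi_*^{-1}S+E^v)+c\bigl(\tfrac12\pi_*^{-1}\Theta+(1-\delta)E\bigr).$$
In the remaining case, put $W=Z$ and $\Psi_c=c\Theta$.

In both cases $(W,\Psi_c)$ is $\delta/2$-lc, and $\Psi_1-\Psi_0$ is big. Let $c\leq1$ be the least number for which $K_W+\Psi_c$ is pseudo-effective on the generic fibre. In the first case, $c>0$ by the assumption on $S$ and rational connectedness. In the second case, $c>1/2$.

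By \cite{bchm}, $c$ is rational and $K_W+\Psi_c$ has a good minimal model over $T$. Its ample model has smaller dimension. Over this ample model, run an MMP for $K+\Psi_{c'}$ with $0<c'<c$. We reach a Mori fibre space $g\colon Y\to Z_1$ and a $\delta/2$-lc pair $(Y,\Psi)$, where $\Psi$ is the transform of $\Psi_c$. Moreover,
$$K_Y+\Psi\sim_\Q g^*(K_{Z_1}+D),$$
and this divisor is nef over $T$.

The divisor $\Psi-\frac\delta2\Sigma$ is effective in the first case and big in the second. Proposition \ref{fano} gives $S_1$ satisfying (2), with $D-\varepsilon S_1$ pseudo-effective.

Since $\Psi$ is big, we can write $\Psi\sim_\Q\Psi'+g^*H$ with $H$ ample and $(Y,\Psi')$ a $\delta/4$-lc pair. Apply (F4) to $\Psi'$, and use $H/2$ to replace the nef part of the generalized pair by a general effective divisor. This gives a big boundary $\Theta_1\sim_\Q D$ such that $(Z_1,\Theta_1)$ is $\delta_1$-lc, where $\delta_1$ depends only on $n$ and $\delta$. Taking $\delta_1\leq\varepsilon/2$ makes $\Theta_1-\delta_1S_1$ big.

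On a common resolution, $K_W+\Psi_1$ exceeds $K_Y+\Psi$ by an effective divisor. The difference between $K_Z+\Theta$ and the push-forward of $K_W+\Psi_1$ is $(\Theta-\delta S)/2$ or zero. This proves (1).
\end{proof}

Let $f\colon X\dashrightarrow T$ be a fibration of smooth projective varieties. Call $T$ \emph{neat for $X$} if every prime divisor of $X$ dominates either $T$ or a divisor of $T$. This holds for all sufficiently high models $T$: it is enough to extract the restrictions to $k(T)$ of finitely many divisorial valuations. We define $f^*$ by pull-back on the domain of definition of $f$.

\begin{thm}\label{ineq}
There is $\varepsilon_1=\varepsilon_1(n)\in(0,1/3]$ with the following property. Let $X$ be smooth projective of dimension at most $n$. Let $A$ be a big semiample $\Q$-divisor with $K_X+A$ pseudo-effective. If $f\colon X\dashrightarrow T$ is a fibration and $T$ is neat for $X$, then
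$$K_X+A-f^*\bigl(K_T+2\varepsilon_1\cN(f)_T\bigr)$$
is pseudo-effective.
\end{thm}
\begin{proof}
Resolve $f$ by a smooth model $Z_0\to X$. Let $\Theta_0$ be a general $\Q$-divisor with small coefficients in the class of the pull-back of $A$. Then $(Z_0,\Theta_0,0)$ is a $1/2$-datum.

Apply Lemma \ref{step} repeatedly, each time discarding the horizontal part of $S_i$. After at most $n$ steps we reach a $\delta$-datum $(Z_s,\Theta_s,S_s)$ with $\sigma\colon Z_s\to T$ birational. Here $\delta$ depends only on $n$. So the initial datum dominates $K_T+\delta\sigma_*S_s$.

Let $P\subset T$ be a prime divisor outside $\sigma_*S_s$. By Lemma \ref{step}(2), it has a split extension that is a vertical prime divisor of $Z_{s-1}$ outside $S_{s-1}$. Continuing up the tower gives a split extension to $k(X)$. Hence $\cN(f)_T\leq\sigma_*S_s$.

Finally, push forward to $X$. By neatness, divisors whose image in $T$ has codimension at least two are exceptional over $X$.
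\end{proof}

\begin{lem}\label{contract}
Let $f\colon X\dashrightarrow T$ be a dominant map of smooth projective varieties. Let $M$ and $B$ be $\Q$-divisors on $X$ and $T$ such that $M-f^*(K_T+2B)$ and $K_T+B$ are pseudo-effective. If $C$ is a free rational curve with $M\cdot C=0$, then $f$ contracts a general deformation of $C$.
\end{lem}
\begin{proof}
A general deformation, again denoted by $C$, avoids the indeterminacy locus. We have
$$(K_T+2B)\cdot f_*C\leq0\leq(K_T+B)\cdot f_*C.$$
Hence $K_T\cdot f_*C\geq0$. If these curves were not contracted, their images would form a covering family of rational curves, on which $K_T$ is negative.
\end{proof}

Call a fibration \emph{birationally Fano} if its generic fibre is birational to a smooth Fano variety.

\begin{cor}\label{unique1}
Let $f\colon X\dashrightarrow T$ be a fibration with $\dim X\leq n$ and with $\cN(f)$ $\varepsilon_1$-large. Then $k(T)\subset k(Z)$ for every birationally Fano fibration $X\dashrightarrow Z$. In particular, $X$ has at most one birationally Fano fibration whose marking $\cN$ is $\varepsilon_1$-large.
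\end{cor}
\begin{proof}
Embed the smooth Fano model of the generic fibre by $-jK$, and take its closure in $\BP^a\times Z$. Resolve away from the generic fibre, and use the result as a model of $X$. Let $A$ be the sum of the pull-backs of $\frac1j\oo(1)$ and of a sufficiently ample divisor on $Z$. Then $A$ is big and semiample. The divisor $K_X+A$ is pseudo-effective and is trivial on a general fibre.

By Theorem \ref{ineq} and Lemma \ref{contract}, $f$ contracts general very free curves in the fibres of $X\to Z$. So it is constant on a general fibre.
\end{proof}

\section{Rational surfaces over split tori}

Let $K$ be a field of characteristic zero. By a \emph{Mori surface} over $K$ we mean a smooth del Pezzo surface of Picard number one, or a smooth conic bundle of Picard number two over a conic $B$. In the second case, write $\alpha\in\br K(B)$ for the class of the generic fibre and $\Sigma\subset B$ for its ramification divisor. The degree of such a surface $F$ is $K_F^2=8-\deg\Sigma$.

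Every birational map between Mori surfaces is a composition of links. By Iskovskikh's classification \cite[Theorem 2.6]{is}, a link starting in degree at most four is one of the following:
\begin{itemize}
\item[(L1)] a Bertini or Geiser link, whose two ends are isomorphic as Mori surfaces;
\item[(L2)] an elementary transformation of conic bundles, which preserves $(B,\alpha)$;
\item[(L3)] the blow-up of a rational point on a quartic del Pezzo surface, giving a conic bundle of degree three, or its inverse;
\item[(L4)] the exchange of the two conic bundle structures on a quartic del Pezzo surface of Picard number two.
\end{itemize}
In particular, having degree at most four is a birational property of Mori surfaces. The degree itself is invariant once it is at most two.

\begin{defn}
Let $v$ be a discrete valuation of $K$ of residue characteristic zero. A del Pezzo surface is \emph{good at $v$} if it extends to a smooth del Pezzo scheme over $\oo_v$. A Mori conic bundle is \emph{good at $v$} if $B$ has a smooth projective model over $\oo_v$ in which the closure of $\Sigma$ is \'etale, and $\alpha$ is unramified along the special fibre.

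For a fibration $f\colon X\dashrightarrow T$ in surfaces, let $\cD(f)$ be the set of divisorial valuations of $k(T)$ at which no Mori surface birational to the generic fibre is good.
\end{defn}

Spreading out shows that $\cD(f)$ is a marking. It is invariant under all birational automorphisms of $X$ that preserve $k(T)$.

After elementary transformations, a good conic bundle extends to a smooth projective scheme over $\oo_v$. One takes the standard conic bundle associated with a maximal order for $\alpha$ \cite{am,sa}. Near $\Sigma=\{s=0\}$, it has the form $x^2-uy^2=sz^2$ with $u$ a unit. In particular, the components of the singular fibres are defined over an unramified extension.

\begin{lem}\label{links}
For Mori surfaces of degree at most four, being good at $v$ is a birational invariant.
\end{lem}
\begin{proof}
Only (L3) and (L4) need attention. A split quartic del Pezzo surface is the blow-up of five points on a plane conic. These points are projectively equivalent to the five singular members $q_1,\dots,q_5$ of its pencil of quadrics. A smooth del Pezzo model is unique if it exists, since four of the points fix the coordinates of the plane. So such a model descends from the strict henselization. It follows that a quartic del Pezzo surface $F$ is good if and only if its lines are defined over an unramified extension and the $q_i$ remain distinct on some smooth model of the pencil.

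In (L3), the base $B$ is the pencil, $\Sigma=\{q_1,\dots,q_5\}$, and $\alpha$ is the even Clifford class of the generic quadric. If $F$ is good, then so is the conic bundle. Conversely, if the conic bundle is good, inertia acts trivially on its geometric Picard group. The criterion then shows that $F$ is good.

In (L4), the two conic bundles come from the two rulings of one singular quadric, say $q_5$. The discriminant of each is geometrically projectively equivalent to $\{q_1,\dots,q_4\}$. Suppose that the first bundle is good. Then the lines are defined over an unramified extension, and $q_1,\dots,q_4$ remain distinct on a unique smooth model of the pencil.

If $q_5$ remains distinct from them, then $F$ is good, and so are both bundles. Otherwise $q_5$ has the same reduction as exactly one other $q_i$. This $q_i$ is defined over the henselization. In coordinates diagonalizing the pencil, it determines the involution $x_i\mapsto-x_i$ of $F$. The involution is defined over the henselization and exchanges the two rulings of $q_5$. Thus the two bundles are isomorphic there, and the second one is good as well.
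\end{proof}

\begin{prop}\label{ruled}
Let $f\colon X\dashrightarrow T$ be a fibration in surfaces with $k(T)=L(t)$. If no closed point of $\GmL$ belongs to $\cD(f)$, then $X$ is ruled.
\end{prop}
\begin{proof}
Put $E=k(X)$, and let $\mu$ be a new variable. We first construct an automorphism $\varphi$ of $E(\mu)$ over $L(\mu)$ with $\varphi(t)=\mu^et$ for some $e>0$. We use two observations.

(i) Let $\mathcal U\to\GmL$ be an \'etale locally trivial family of projective schemes, or of pairs, with finite automorphism groups. Consider the scheme of isomorphisms between its pull-backs under $(\lambda,t)\mapsto t$ and $(\lambda,t)\mapsto\lambda t$. It is finite \'etale over $\GmL^2$ and has the identity section over $\lambda=1$. After a substitution $\lambda=\mu^e$, this cover is pulled back from the second factor, so the section extends. We obtain a morphism $a\colon\Gm\times\mathcal U\to\mathcal U$ over $(\mu,t)\mapsto\mu^et$, equal to the identity at $\mu=1$.

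(ii) Let $U$ be smooth over $L$, let $a\colon\Gm\times U\to U$ be the identity at $\mu=1$, and let $\beta\in\br U$. We have
$$\br(\Gm\times U)=\br U\oplus H^1(U,\Q/\Z).$$
Hence $a^*\beta-\mathrm{pr}^*\beta$ is a cyclic class $(\chi,\mu)$. It vanishes after $\mu$ is replaced by a suitable power.

Let $F$ be a Mori surface birational to the generic fibre. Suppose first that $K_F^2\leq4$. By Lemma \ref{links}, $F$ is good at every closed point of $\GmL$.

If $F$ is del Pezzo, it extends to a smooth family. After extending $L$ and taking a root of $t$, this family is the blow-up of $\BP^2$ along sections in general position. Normalize four of them to be the standard frame. The affine coordinates of the others omit $0,1,\infty$, so they are constant. Now (i) gives $\varphi$.

If $F$ is a conic bundle, then $\deg\Sigma\geq4$. The same argument with cross-ratios shows that the family $(B,\Sigma)$ is \'etale locally trivial. Apply (i) to it, and apply (ii) to $\alpha$ on the complement of $\Sigma$. A conic is determined by its Brauer class, so again we get $\varphi$.

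Suppose now that $K_F^2\geq5$. Elagin, Schneider and Shinder \cite{ess} attach to $F$ a finite collection of pairs $(K_i,\beta_i)$, its nontrivial atoms. Here $K_i$ is a finite extension of the ground field and $0\neq\beta_i\in\br K_i$. They prove that two Mori surfaces of degree at least five are birational if and only if their collections agree. Each of these atoms is generated by a Galois orbit of line bundles; see also \cite{ab}. Thus $K_i$ is the field of definition of a geometric divisor class, and $\beta_i$ is the obstruction to representing it by a line bundle. This description is compatible with purely transcendental extensions.

At each closed point of $\GmL$, we may compute the atoms on a Mori surface that has a smooth projective model there. The relative Picard scheme of this model is a union of finite \'etale schemes. So $K_i$ and $\beta_i$ are unramified at that point. Hence $K_i$ is the function field of a finite \'etale cover $U_i\to\GmL$, and $\beta_i\in\br U_i$. By (i) and (ii), the pull-backs of $F$ under $t\mapsto t$ and $t\mapsto\mu^et$ have the same nontrivial atoms for a suitable $e$. They are therefore birational, and we obtain $\varphi$.

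We finish with the degeneration argument of Matsusaka and Mumford \cite{mm}. Let $w$ be the $\mu$-adic valuation of $E(\mu)$, and put $w'=w\circ\varphi$. Then $w'$ is divisorial, and its residue field is $L$-isomorphic to $E$. Since $w'(t)=e>0$, we have $w'\neq w$. Let $\mathcal X$ be a smooth projective model of $E$ over $L$. The centre of $w'$ on $\mathcal X\times\mathbb A^1$ is a proper subvariety of $\mathcal X\times\{0\}$. An exceptional divisor over a regular scheme is ruled, by Abhyankar's lemma \cite[VI.1.2]{ko}. So $E$ is ruled over $L$, and hence over $k$.
\end{proof}

Say that a fibration in surfaces has \emph{type $N$} if $\deg\Sigma\leq N$ for every Mori conic bundle birational to its generic fibre.

\begin{prop}\label{unique2}
There is $\varepsilon_2=\varepsilon_2(n,N)\in(0,1/3]$ such that an $n$-fold $X$ has at most one fibration $f$ in surfaces of type $N$ for which $\cD(f)$ is $\varepsilon_2$-large.
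\end{prop}
\begin{proof}
Let $f\colon X\dashrightarrow T$ have type $N$.

\emph{Step 1.} Suppose that $f$ factors as $X\dashrightarrow Z\to T$, both generic fibres being conics. Let $\alpha\in\br k(Z)$ be the class of the first, and let $S$ be its ramification divisor on $Z$. We claim that any $\delta$-datum $(Z,\Theta,S)$ with $\delta N<2$ dominates $K_T+\delta_1\cD(f)_T$.

Apply Lemma \ref{step}. The resulting map $Z_1\to T$ is birational. At a prime divisor of $T$ outside the push-forward of $S_1$, the generic fibre of $(Z,S)\to T$ has a smooth model. The special fibre of this model is a divisor of $Z$ outside $S$, so $\alpha$ is unramified along it. Hence the Mori conic bundle defined by $\alpha$ is good there. This proves the claim.

\emph{Step 2.} We show that Theorem \ref{ineq} holds for $f$ with $2\varepsilon_2\cD(f)_T$ in place of $2\varepsilon_1\cN(f)_T$. Start with the datum $(Z_0,\Theta_0,0)$ from its proof, and apply Lemma \ref{step} once. As $\Theta_0$ is nef, the programs in that lemma contract only $K$-negative curves on the generic fibre. Hence the generic fibre of $Y\to T$ is a Mori surface.

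If $Z_1\to T$ is birational, this surface is del Pezzo and is good outside $S_1$. Otherwise $Y\to Z_1$ is a fibration in conics, and $S_1$ contains its ramification divisor. Decrease $S_1$ and $\delta_1$, and apply Step 1. In either case the initial datum dominates $K_T+2\varepsilon_2\cD(f)_T$, with $\varepsilon_2$ depending only on $n$ and $N$. Pushing forward to $X$ gives the inequality.

\emph{Step 3.} Let $f\colon X\dashrightarrow T$ and $f'\colon X\dashrightarrow T'$ both be as in the statement. By Step 2 and the proof of Corollary \ref{unique1}, $f$ factors through every birationally Fano fibration of $X$. If the generic fibre of $f'$ is birational to a del Pezzo surface, then $k(T)\subset k(T')$.

Otherwise $f'$ factors as $X\dashrightarrow Z\to T'$ with conic fibres, and $f$ also factors through $Z$. Choose $Z$ adapted to the ramification of the first conic, and let $S$ be the ramification divisor. Put $\delta=1/(N+3)$. Choose an ample $\Q$-divisor $A$ such that $K_Z+\delta S+A$ has degree zero on a general fibre of $Z\to T'$. After adding a pull-back from $T'$ to $A$, this divisor is pseudo-effective.

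Take $T$ neat for $Z$, and resolve the map $g\colon Z\dashrightarrow T$ by an adapted model. On this model, consider $\delta$ times the ramification divisor plus a general member of the pull-back of $A$. By \eqref{terminal}, this boundary gives a $\delta$-datum as in Step 1. After decreasing $\varepsilon_2$ in terms of $n$ and $N$, we find that
$$K_Z+\delta S+A-g^*\bigl(K_T+2\varepsilon_2\cD(f)_T\bigr)$$
is pseudo-effective. By Lemma \ref{contract}, $g$ contracts the general fibres of $Z\to T'$. So again $k(T)\subset k(T')$.

The two fields have the same transcendence degree and are algebraically closed in $k(X)$. Hence they are equal.
\end{proof}

\section{Characterizations of rational and ruled varieties}

\begin{lem}\label{conic}
Let $C$ be a conic over $L(t)$ whose class is unramified on $\GmL$. Then $L(t)(C)$ is $L$-isomorphic to the function field of $\BP^1\times C_0$ for a conic $C_0$ over $L$.
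\end{lem}
\begin{proof}
The class of $C$ is $\alpha_0+(a,t)$ with $\alpha_0\in\br L$ and $a\in L^*$. If $a$ is a square, then $\alpha_0$ has index at most two, and $C$ is defined over $L$.

Otherwise, the index of this class over $L((t))$ is twice the index of $\alpha_0$ over $L(\sqrt a)$. So $\alpha_0$ splits over $L(\sqrt a)$, and $\alpha_0=(a,b)$ for some $b\in L^*$. Then $C$ has the affine equation $u^2-av^2=bt$, and its function field is $L(u,v)$.
\end{proof}

\begin{thm}\label{one}
Let $X$ be a rationally connected variety of dimension $n\geq2$ over $k$. There is a constant $m(X)$ such that if $(\Z/m\Z)^{n-1}\subset\bir(X)$ for some $m>m(X)$, then $X$ is birational to $\BP^{n-1}\times C$ for a conic $C$ over $k$.
\end{thm}
\begin{proof}
Lemma \ref{torus} gives a finite abelian group $G\subset\bir(X)$, an integer $m'\geq m/J(n)$, and a $G$-equivariant fibration $f\colon X\dashrightarrow T$ with the following properties:
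\begin{itemize}
\item the image of $G$ in $\bir(T)$ contains $(\Z/m'\Z)^{\dim T}$;
\item the generic fibre is birational to $\BP^j\times C$ for a conic $C$ and some $j\geq0$.
\end{itemize}
Among all such fibrations, choose one with $\dim T$ minimal. We must show that $T$ is a point, so suppose that it is not.

The fibration $f$ is birationally Fano. By Corollary \ref{unique1}, $X$ has at most one such fibration whose marking $\cN$ is $\varepsilon_1$-large. By Lemma \ref{bounded}, the finite groups preserving that marked base have order bounded in terms of $X$. Hence $\cN(f)$ is not $\varepsilon_1$-large when $m$ is large.

Apply Lemma \ref{dich} to $(T,\cN(f))$ and the image of $G$. For large $m$, case (b) contradicts the rank bound in Lemma \ref{torus}. Therefore $k(T)=L(t)$, and $C$ is unramified on $\GmL$. The image of $G$ on $L$ contains $(\Z/m'\Z)^{\dim T-1}$. By Lemma \ref{conic}, $k(X)$ is the function field of $\BP^{j+1}\times C_0$ over $L$. This contradicts the minimality of $\dim T$.
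\end{proof}

Conversely, $\BP^{n-1}\times C$ carries a faithful action of $(\Z/m\Z)^{n-1}$ for every $m$. This proves Theorem \ref{A}.

\begin{thm}\label{two}
Let $X$ be a rationally connected variety of dimension $n\geq3$ over $k$. There is a constant $m(X)$ such that if $(\Z/m\Z)^{n-2}\subset\bir(X)$ for some $m>m(X)$, then $X$ is ruled.
\end{thm}
\begin{proof}
Lemma \ref{torus} gives a finite abelian group $G$ and a $G$-equivariant fibration $f\colon X\dashrightarrow T$ in surfaces. The image of $G$ on $T$ contains $(\Z/m'\Z)^{n-2}$, where $m'$ tends to infinity with $m$. Put $N=\max\{7,\lceil2/\varepsilon_1\rceil\}$. We first reduce to the case where $f$ has type $N$.

Run a $G$-equivariant MMP over $T$. Either the generic fibre is birational to a del Pezzo surface, or there is an equivariant factorization
$$X\overset{g}{\dashrightarrow}Z\dashrightarrow T$$
with conic fibres. In the second case, $\cN(g)$ is not $\varepsilon_1$-large for large $m$, by Corollary \ref{unique1} and Lemma \ref{bounded}. Apply Lemma \ref{dich} to $(Z,\cN(g))$.

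In case (a), $X$ is ruled by Lemma \ref{conic}. In case (b), we get an equivariant fibration $Z\dashrightarrow T'$ with kernel of bounded order. Lemma \ref{torus} forces $\dim T'=n-2$. On the generic fibre of $Z\dashrightarrow T'$, the ramification divisor has degree less than $2/\varepsilon_1$. Replace $T$ by $T'$, and decrease $m'$ by a bounded factor.

In all remaining cases, some Mori surface birational to the generic fibre of $f$ has degree at least $8-N$. By (L1)--(L4), all of them do. Thus $f$ has type $N$.

By Proposition \ref{unique2} and Lemma \ref{bounded}, the marking $\cD(f)$ is not $\varepsilon_2$-large when $m$ is large. Apply Lemma \ref{dich} to $(T,\cD(f))$. Case (b) is excluded by Lemma \ref{torus}. In case (a), $X$ is ruled by Proposition \ref{ruled}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jordan}]
By \cite[Theorem 4.2]{ps1}, a subgroup of bounded index fixes a point on a smooth equivariant model, and so embeds in $\mathrm{GL}_n(k)$. By Jordan's theorem, a further subgroup of bounded index has the form $\prod_{i=1}^n\Z/m_i\Z$ with $m_1\mid\dots\mid m_n$.

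This group contains $(\Z/m_2\Z)^{n-1}$. If $X$ is not rational, Theorem \ref{one} bounds $m_2$, and we discard the first two factors. If $X$ is not ruled, Theorem \ref{two} bounds $m_3$ in the same way, and we discard the first three.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
For large $p$, the image of $(\Z/p\Z)^r$ on the base of the MRC fibration has rank at most $2\nu$ \cite[Proposition 2.12]{xu}. So the kernel has rank at least $r-2\nu$. Apply Theorem \ref{one} or Theorem \ref{two} to the generic fibre, over the function field of the base.
\end{proof}

\begin{exam}\label{example}
The constant in Theorem \ref{one} cannot depend on $n$ alone when $n\geq3$. Let $Y_m$ be the conic bundle over $\BP^1\times\BP^1$ with generic fibre
$$u^2=(x^m-1)v^2+(y^m-1)w^2.$$
The variety $X_m=Y_m\times\BP^{n-3}$ has a faithful birational action of $(\Z/m\Z)^{n-1}$. The Brauer class ramifies along the $2m$ lines given by $x^m=1$ and $y^m=1$, and it is unramified outside these and the two lines at infinity. So the marking $\cN$ of $X_m\dashrightarrow\BP^1\times\BP^1$ is $\varepsilon_1$-large for $m\geq2/\varepsilon_1$.

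If $X_m$ were rational, its map to a point would be birationally Fano. This contradicts Corollary \ref{unique1}. Thus $X_m$ is not rational for any such $m$.
\end{exam}

\end{document}
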